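\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.54cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\sy}{\mathsf y}
\newcommand{\dd}{\mathrm d}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Div}{div}

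\title[Heat equation for the Gaspard--Gilbert model]{Variational convergence to the heat equation for the Gaspard--Gilbert energy exchange model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; Secondary 82C22, 82C70.}

\begin{document}

\begin{abstract}
We derive the nonlinear heat equation $\gamma\partial_tU=\kappa\Div(U^m\nabla U)$ as the diffusive limit of a class of stochastic energy exchange models. The result holds in every dimension and for all times, starting from local equilibrium with a smooth positive temperature. The class contains the processes with $m=1/2$ that Gaspard and Gilbert obtained from confined hard discs and spheres. These are non-gradient, their rates are degenerate and unbounded, and their energy current is not controlled by the entropy. We pass to the limit in an entropy--dissipation balance for the forward Kolmogorov equation in which each site is weighted by the macroscopic temperature. The energy current drops out of this balance and is replaced by an entropy flux, which can be controlled. We also prove Varadhan's decomposition of closed forms for these rates.
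\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We prove that a lattice of energies, exchanged between neighbours at a rate which grows like the square root of the energy involved, obeys a nonlinear heat equation on the diffusive scale. The limit is obtained from the entropy--dissipation balance of the law of the process. Local equilibrium is propagated in the sense of relative entropy.

\subsection{Setting}
In the billiards of \cite{BLPS}, each ball is trapped in its own cell and can collide with the balls in adjacent cells. Gaspard and Gilbert \cite{GG08,GG09} proposed to derive Fourier's law for such systems in two steps. First, when collisions between balls are rare, the kinetic energies should follow a Markov jump process. Second, the diffusive limit of that process should be a heat equation whose conductivity is proportional to the square root of the temperature. The second step motivated the work \cite{GKS,Sas15} and has, to our knowledge, remained open even in dimension one. We carry it out here.

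Let $d\ge1$ and $\T_N=(\Z/N\Z)^d$. A configuration is a vector of energies $\eta\in(0,\infty)^{\T_N}$. For a bond $b=(x,y)$ with $y=x+e_i$, put $s_b=\eta_x+\eta_y$ and $a_b=\eta_x/s_b$. For $a\in(0,1)$, the configuration $\eta^{b,a}$ is obtained by replacing $(\eta_x,\eta_y)$ with $(as_b,(1-a)s_b)$. We write
\[
\nabla_bg(\eta,a)=g(\eta^{b,a})-g(\eta),\qquad w_b(\eta,a)=s_b^m\,k(a_b,a),
\]
where $k$ is the collision kernel. With $\beta$ the $\mathrm{Beta}(\gamma,\gamma)$ law, the generator is
\begin{equation}\label{eq:gen}
L_Ng(\eta)=N^2\sum_b\int_0^1w_b(\eta,a)\,\nabla_bg(\eta,a)\,\beta(\dd a).
\end{equation}
The total energy $E=\sum_x\eta_x$ is conserved, and the rates are bounded on each level set of $E$. Hard discs correspond to $(m,\gamma)=(1/2,1)$ and hard spheres to $(m,\gamma)=(1/2,3/2)$. Their kernels are given in Appendix~\ref{app}.

Let $\pi$ be the product of the measures $\Gamma(\gamma)^{-1}\eta_x^{\gamma-1}\dd\eta_x$, over a set of sites that will be clear from the context. The equilibrium $\nu_\theta$ at temperature $\theta$ is the product measure whose marginals have the $\pi$-density
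\[
\rho_\theta(z)=\theta^{-\gamma}e^{-z/\theta}.
\]
Its mean energy per site is $\gamma\theta$. For a positive function $U$ on $\T^d=(\R/\Z)^d$, the local equilibrium $\nu^N_U$ is the product measure with temperature $U(x/N)$ at $x$. The law $\mu^N_t=f_t\pi$ of the process solves the forward Kolmogorov equation
\begin{equation}\label{eq:FKE}\tag{\textsf{FKE}}
\partial_tf_t=L_Nf_t,
\end{equation}
and the limit equation is
\begin{equation}\label{eq:HE}\tag{\textsf{HE}}
\gamma\,\partial_tU=\kappa\Div(U^m\nabla U)\qquad\text{on }\T^d.
\end{equation}
For smooth positive initial data, \eqref{eq:HE} has a unique global smooth solution, which stays between $\min U_0$ and $\max U_0$ \cite{LSU}.

The constant $\kappa$ is defined on the infinite lattice. Let $(\tau_x\eta)_y=\eta_{x+y}$ and $b_i=(0,e_i)$. A \emph{form} at temperature $\theta$ is a tuple $\xi=(\xi_1,\dots,\xi_d)$ of functions of $(\eta,a)$ with finite norm for the scalar product
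\[
\langle\xi,\xi'\rangle_\theta=\frac12\sum_{i=1}^d(\nu_\theta\otimes\beta)\big[w_{b_i}\,\xi_i\,\xi_i'\big].
\]
For $b=(x,x+e_i)$ we set $\xi_b(\eta,a)=\xi_i(\tau_x\eta,a)$. The \emph{linear} forms $\omega^1,\dots,\omega^d$ and the \emph{exact} forms $\dd g$ are
\[
\omega^j_i=\delta_{ij}\nabla_{b_i}\eta_{e_i},\qquad(\dd g)_i=\sum_{x\in\Z^d}\nabla_{b_i}(g\circ\tau_x).
\]
Here $g$ is bounded, measurable and local, that is, it depends on finitely many sites. Then
\begin{equation}\label{eq:kappa}
\kappa=\inf_g\|\omega^1+\dd g\|_1^2 .
\end{equation}

\subsection{Variational convergence}
Hoeksema, Lam and Schlichting \cite{HLS} derive the exchange-driven growth equations from a particle system by passing to the limit in the entropy--dissipation balance of its forward Kolmogorov equation. The dissipation is a convex one-homogeneous function of densities and fluxes, and is therefore lower semicontinuous. The conserved quantity is allowed to concentrate, and their limiting entropy is affine in the concentrated part. We apply this idea to \eqref{eq:gen}.

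Concentration is the main obstacle. The Gamma law has an exponential tail, so the entropy controls the first moment of the energy and no higher one. The energy current is of order $s_b^{1+m}$. Consequently we cannot pass to the limit in the conservation law. The relative entropy $H(\mu^N_t|\nu^N_{U_t})$ has the same defect, because it contains the term $\sum_x\eta_x/U_t(x/N)$, whose time derivative is a current.

We avoid the conservation law by localising the entropy balance. For $A\subset\T_N$, let $f_{t,A}$ be the marginal density on $A$, and let
\[
S_t(A)=\int f_{t,A}\log f_{t,A}\,\dd\pi .
\]
A dot denotes the time derivative at fixed $A$. For a smooth weight $\phi>0$ on $[0,T]\times\T^d$, put
\begin{equation}\label{eq:P}
A_r(t)=\{x:\phi_t(x/N)>r\},\qquad\cP^\phi_N(t)=N^{-d}\int_0^\infty\dot S_t\big(A_r(t)\big)\,\dd r .
\end{equation}
For a solution of \eqref{eq:HE}, the corresponding quantity is
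\begin{equation}\label{eq:macro}
-\gamma\int\phi\,\partial_t\log U\,\dd u=\kappa\int U^m\big(v\cdot\nabla\phi-\phi|v|^2\big)\,\dd u,\qquad v=\nabla\log U .
\end{equation}
The right-hand side is an entropy flux minus a dissipation. It involves only the power $U^m$ with $m<1$, which the total energy does control. We show that \eqref{eq:macro} survives the limit as an inequality. We then choose $\phi=U$. With this weight the term $\sum_x\eta_x/U_t(x/N)$ becomes the total energy, whose derivative is zero.

\subsection{Assumptions}
The following conditions are in force throughout.

\begin{assumption}[Rates]\label{ass}
We have $0<m<1\le\gamma$. The measurable kernel $k$ satisfies
\begin{gather}
k(a,a')=k(a',a)=k(1-a,1-a'),\qquad \inf k>0,\tag{$K_1$}\label{K1}\\
\sup_a\int k(a,a')^q\,\beta(\dd a')<\infty\quad\text{for some }q\in(1,1/m].\tag{$K_2$}\label{K2}
\end{gather}
\end{assumption}

By \eqref{K1}, the measure $\M_b=w_b\,\pi\otimes\beta$ is invariant under the involution $(\eta,a)\mapsto(\eta^{b,a},a_b)$. Hence $L_N$ is symmetric with respect to $\pi$. Both Gaspard--Gilbert kernels satisfy Assumption~\ref{ass}, see Appendix~\ref{app}.

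\begin{definition}[Regular initial laws]\label{def:reg}
A sequence $(\mu^N_0)$ is \emph{regular} if $\sup_NN^{-d}H(\mu_0^N|\nu_1)<\infty$ and, for each $N$, there is $C_N>0$ with $C_N^{-1}e^{-C_NE}\le f_0\le C_Ne^{-E/C_N}$.
\end{definition}

The pointwise bounds serve only to justify differentiation at fixed $N$. They are not needed in Theorem~\ref{thm:main}.

\subsection{Main results}
For a finite set $\La$, let $E_\La=\sum_{x\in\La}\eta_x$. A form $\xi$ at temperature $\theta$ is \emph{closed} if for every box $\La$ there is a function $F$, called a primitive, such that $\nu_\theta[E_\La^mF^2]<\infty$ and $\xi_b=\nabla_bF$ for all bonds $b\subset\La$. Let $\cX_\theta$ be the closure of the space of exact forms.

\begin{theorem}[Decomposition of closed forms]\label{thm:closed}
We have $0<\kappa<\infty$. For every closed form $\xi$ at temperature $\theta$ there is a unique $v\in\R^d$ such that $\xi-\theta^{-1}\sum_iv_i\omega^i\in\cX_\theta$.
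\end{theorem}

The next theorem is the variational convergence statement. Its limit object is a Young measure for the local temperature, together with a field $v$ that plays the role of $\nabla\log\theta$.

\begin{theorem}[Weighted entropy--dissipation inequality]\label{thm:EDI}
Let $(\mu_0^N)$ be regular and $T>0$. Every subsequence has a further subsequence for which there are a measure $\sy(\dd t,\dd u,\dd\theta)$ on $[0,T]\times\T^d\times(0,\infty)$, with Lebesgue marginal in $(t,u)$, and a field $v(t,u,\theta)\in\R^d$, with $\int(\theta+\theta^m|v|^2)\,\dd\sy<\infty$, such that the following holds. Let $\sy_t$ be the restriction of $\sy$ to times in $[0,t]$, where $t\le T$.
\begin{enumerate}[label=(\alph*)]
\item For continuous $\varphi$ and bounded measurable local $g$,
\[
\int_0^tN^{-d}\sum_x\varphi_{t'}(x/N)\,\mu^N_{t'}[g\circ\tau_x]\,\dd t'\to\int\varphi\,\nu_\theta[g]\,\dd\sy_t .
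\]
\item For smooth $\varphi$, we have $\int\theta^m(\nabla\varphi+m\varphi\,v)\,\dd\sy_t=0$.
\item For smooth $\phi>0$,
\[
\limsup_{N\to\infty}\int_0^t\cP_N^\phi(t')\,\dd t'\le\kappa\int\theta^m\big(v\cdot\nabla\phi-\phi|v|^2\big)\,\dd\sy_t .
\]
\end{enumerate}
\end{theorem}

From it we deduce the hydrodynamic limit.

\begin{theorem}[Propagation of local equilibrium]\label{thm:main}
Let $U$ solve \eqref{eq:HE} with smooth positive initial data, and let $T>0$. There is $C<\infty$ such that, for any initial laws $\mu_0^N$ and any $t\in[0,T]$,
\[
\limsup_{N\to\infty}N^{-d}H\big(\mu^N_t\,\big|\,\nu^N_{U_t}\big)\le C\limsup_{N\to\infty}N^{-d}H\big(\mu^N_0\,\big|\,\nu^N_{U_0}\big).
\]
\end{theorem}

\begin{corollary}[Heat equation]\label{cor}
Suppose $H(\mu_0^N|\nu^N_{U_0})=o(N^d)$, for instance $\mu_0^N=\nu^N_{U_0}$. Then for all $t\ge0$ and $\varphi\in C(\T^d)$,
\[
\lim_{N\to\infty}\mu_t^N\bigg[\Big|N^{-d}\sum_x\varphi(x/N)\,\eta_x-\gamma\int\varphi\,U_t\,\dd u\Big|\bigg]=0 .
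\]
Moreover, the entropy production converges:
\[
\lim_{N\to\infty}N^{-d}\big(H(\mu_0^N|\nu_1)-H(\mu_t^N|\nu_1)\big)=\kappa\int_0^t\!\!\int U^{m-2}|\nabla U|^2\,\dd u\,\dd t'.
\]
\end{corollary}

\subsection{Relations to previous works and implications for future works}

\subsubsection*{Energy exchange models}
The model of Kipnis, Marchioro and Presutti \cite{KMP} has $m=0$ and is accessible by duality. The porous medium equation was derived in \cite{FIS} from a stick process with energy-dependent rates, which is of gradient type and attractive. For processes of the form \eqref{eq:gen}, Grigo, Khanin and Sz\'asz \cite{GKS} proved a spectral gap of order $N^{-2}$ when the rates are bounded below. Sasada \cite{Sas15} proved it for degenerate rates, including those of Gaspard and Gilbert; see also \cite{CPT}. The non-gradient character of the model and the variational formula \eqref{eq:kappa} are discussed in \cite{Sas16,GG17}. These works do not prove a scaling limit for the energy profile.

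\subsubsection*{The non-gradient method}
Decompositions of closed forms go back to Varadhan \cite{Var} and Quastel \cite{Qua}; see \cite{KL}. Bannai and Sasada \cite{BS} treat general product measures on finite state spaces with non-degenerate weights, and survey the few known cases with continuous state space. One of these is the chain of oscillators in \cite{OS}, where the result concerns equilibrium fluctuations. Our proof of Theorem~\ref{thm:closed} keeps Varadhan's device of averaging translates of a conditional expectation of a primitive. It makes the boundary terms vanish by an ergodic argument, modelled on the sublinearity of correctors in stochastic homogenisation \cite{Koz}. Transporting the larger of two energies and using a third site to remove the degeneracy are ideas related to \cite{Sas15}. The identification of the limiting force in Section~\ref{sec:ident} follows the pattern of two-scale convergence \cite{All}.

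\subsubsection*{Entropy methods}
The variational approach of \cite{HLS} descends from \cite{SS}. It was applied to the exclusion process in \cite{FS}, and recently to hypersingular interactions in \cite{MS}. The form of Theorem~\ref{thm:main} is that of Yau's relative entropy method \cite{Yau}. Weighting the entropy by the temperature of a smooth solution is known in continuum thermodynamics \cite{Daf}. Feireisl and Novotn\'y \cite{FN} use it to prove weak--strong uniqueness from a local entropy inequality and the conservation of total energy alone. Entropies of marginals and their boundary fluxes were used for infinite systems by Holley \cite{Hol} and Fritz \cite{Fri}, and integration over level sets is the Lov\'asz extension of a set function \cite{Lov}. What we add is a microscopic version of the temperature-weighted functional (Section~\ref{sec:FKE}) and the exact identification of its entropy flux (Section~\ref{sec:flux}).

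\subsubsection*{What remains open}
We do not address the first step of the programme of Gaspard and Gilbert, from the billiard to the jump process. We also do not treat rough or vanishing initial temperatures, or initial laws far from local equilibrium. The proof gives no moment bound for the energy current.

\subsection{Structure of this paper}
Section~\ref{sec:forms} proves Theorem~\ref{thm:closed}. Section~\ref{sec:var} contains the weighted balances for the heat equation and for \eqref{eq:FKE}. In Sections~\ref{sec:curves}--\ref{sec:ident} we construct and identify the limit of the local densities and fluxes. Sections~\ref{sec:lsc} and~\ref{sec:flux} treat the dissipation and the entropy flux, and Section~\ref{sec:proofs} concludes.

\section{The exchange forms}\label{sec:forms}
Let $\La_\ell=[-\ell,\ell]^d\cap\Z^d$, and let $|x|$ be the maximum norm of a site. For a finite set $\La$, let $\Pi_\La$ be the conditional expectation given $E_\La$ and the energies outside $\La$. It averages $\eta_\La/E_\La$ over a Dirichlet law, and it is the same for $\pi$ and for every $\nu_\theta$. For any two sites, adjacent or not, put $s_{xy}=\eta_x+\eta_y$ and $D_{xy}=1-\Pi_{\{x,y\}}$.

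By scaling it suffices to prove Theorem~\ref{thm:closed} for $\theta=1$. We write $\nu=\nu_1$ and $\|\cdot\|$ for the norm of $L^2(\nu)$, and set $\|\psi\|_b^2=\frac12(\nu\otimes\beta)[w_b\psi^2]$. Assumption~\ref{ass} gives
\begin{equation}\label{eq:equiv}
C^{-1}\nu\big[s_b^m(D_bF)^2\big]\le\|\nabla_bF\|_b^2\le C\,\nu\big[s_b^m(D_bF)^2\big].
\end{equation}

\subsection{Relaxation in finite volume}

\begin{lemma}\label{lem:finite}
Let $\La=\{x_1,\dots,x_n\}$ with $n\ge2$, and write $s_j$ and $D_j$ for the pair $\{x_j,x_{j+1}\}$. There is a bounded operator $\mathcal G$ on $L^1(\pi)$ such that, whenever $E_\La^mg\in L^1(\pi)$,
\begin{equation}\label{eq:green}
E_\La^m(g-\Pi_\La g)=\mathcal G\sum_{j<n}s_j^mD_jg .
\end{equation}
Moreover,
\begin{equation}\label{eq:poinc}
E_\La^m\,\Pi_\La|g-\Pi_\La g|^2\le C\sum_{j<n}\Pi_\La\big[s_j^m|D_jg|^2\big].
\end{equation}
The constant $C$ and the norm of $\mathcal G$ depend only on $n$, $m$ and $\gamma$.
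\end{lemma}

\begin{proof}
By scaling we may work on the simplex $E_\La=1$, with the Markov generator $\mathcal L=-\sum_js_j^mD_j$. Its total jump rate is at most $n$. In any configuration some site has energy at least $1/n$. Update in turn the pairs between that site and $x_1$, with fractions in $[1/4,3/4]$. This gives $\eta_{x_1}\ge c:=4^{-n}/n$, and each update has rate at least $c^m$.

Next update the pairs $1,\dots,n-1$ in order, leaving at $x_j$ an energy in $[\epsilon,2\epsilon]$, where $\epsilon=c/(4n)$. Each of these pairs has total energy in $[c/2,1]$ when it is updated. So its rate, and the density of the new energy on $[\epsilon,2\epsilon]$, are bounded below. Hence the law at time one dominates a fixed multiple of Lebesgue measure on $[\epsilon,2\epsilon]^{n-1}$, for every starting point.

By Doeblin's theorem, $e^{t\mathcal L}-\Pi_\La$ decays exponentially as an operator on $L^\infty$. By symmetry and interpolation it does so on $L^1$ and $L^2$. The decay on $L^2$ is \eqref{eq:poinc}, and $\mathcal G=\int_0^\infty(e^{t\mathcal L}-\Pi_\La)\,\dd t$ gives \eqref{eq:green}.
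\end{proof}

A box can be traversed by a nearest-neighbour path, so the lemma applies to boxes. In particular, two primitives of a closed form on $\La$ differ by a function of $(E_\La,\eta_{\La^c})$. Therefore $D_{xy}F$, and the change of $F$ under a permutation of sites, do not depend on the choice of the box or of the primitive.

The next estimate is known \cite{Cap,Sas15}. We recall Caputo's argument.

\begin{lemma}\label{lem:MF}
If $|\La|=n\ge3$, then
$\Pi_\La|g-\Pi_\La g|^2\le\frac{2\gamma+1}{\gamma n+1}\sum_{\{x,y\}\subset\La}\Pi_\La|D_{xy}g|^2$.
\end{lemma}

\begin{proof}
Let $M=\sum D_{xy}$. For $n=3$ we have $M=3-P_1-P_2-P_3$, where $P_i$ conditions on $\eta_i$ on the simplex. The operator $\varphi\mapsto P_1\varphi(\eta_2)$ preserves the degree of polynomials, and its eigenvalues are $\lambda_j=(-1)^j(\gamma)_j/(2\gamma)_j$. On centred functions it follows that
\[
P_1+P_2+P_3\le\max_{j\ge1}\max\{1+2\lambda_j,\,1-\lambda_j\}=2-\tfrac{\gamma}{2\gamma+1}.
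\]
Thus $M_\triangle^2-M_\triangle\ge\frac\gamma{2\gamma+1}M_\triangle$, where $M_\triangle$ is the operator of a triple $\triangle$. The $D_{xy}$ are orthogonal projections, and they commute for disjoint pairs. For general $n$ this gives
$M^2\ge M+\sum_\triangle(M_\triangle^2-M_\triangle)\ge\frac{\gamma n+1}{2\gamma+1}M$. The kernel of $M$ on the simplex consists of constants, by Lemma~\ref{lem:finite}.
\end{proof}

\subsection{The slope of a form}
Put $c_m=\nu[\eta_0^m]$. The \emph{slope} $v(\xi)\in\R^d$ of a form at temperature $\theta$ is defined by
\begin{equation}\label{eq:slope}
m\,c_m\,\theta^m\,v_i(\xi)=-(\nu_\theta\otimes\beta)\big[(\eta_{e_i}^m-\eta_0^m)\,\xi_i\big].
\end{equation}
If $\xi_i=\nabla_{b_i}F$, the right-hand side equals $\nu_\theta[(\eta_{e_i}^m-\eta_0^m)D_{b_i}F]$.

\begin{lemma}\label{lem:slope}
We have $\theta^m|v(\xi)|^2\le C\|\xi\|_\theta^2$. The slope vanishes on $\cX_\theta$, and $v(\omega^j)=\theta e_j$.
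\end{lemma}

\begin{proof}
The bound follows from $|\eta_{e_i}^m-\eta_0^m|\le s_{b_i}^m$, $\inf k>0$ and the Cauchy--Schwarz inequality. For $\xi=\dd g$, the right-hand side of \eqref{eq:slope} is
\[
\sum_x\big(\mathrm{Cov}(\eta_{e_i}^m,g\circ\tau_x)-\mathrm{Cov}(\eta_0^m,g\circ\tau_x)\big)=0 .
\]
For $\xi=\omega^j$ it is $\delta_{ij}\mathrm{Cov}(\eta_0^m,\eta_0)=\delta_{ij}\,m\,c_m\theta^{1+m}$.
\end{proof}

This proves $\kappa>0$ and the uniqueness in Theorem~\ref{thm:closed}. Clearly $\kappa<\infty$. The linear forms are closed, so it remains to show that a closed form with slope zero belongs to $\cX_1$. We fix such a form $\xi$ for the rest of this section, and $F$ denotes a primitive on a sufficiently large box.

\begin{proposition}[Long exchanges]\label{prop:long}
As $|x-y|\to\infty$, we have $\nu[s_{xy}^m(D_{xy}F)^2]=o(|x-y|^2)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Carrying one energy.} Let $e=e_i$, let $\sigma$ swap $\eta_0$ and $\eta_e$, and put
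\[
\psi=F\circ\sigma-F=(D_{b_i}F)\circ\sigma-D_{b_i}F .
\]
Then $\nu[s_{b_i}^m\psi^2]<\infty$. Since $\nu[s_{b_i}^{-m}]<\infty$, the function $\psi$ is integrable, and $\nu[\psi]=0$ by antisymmetry. Let $C_n$ carry the energy at $0$ to $ne$ by $n$ successive swaps. With $\Theta=\tau_e\circ\sigma$, translation covariance gives
\[
F\circ C_n-F=\sum_{j<n}\psi\circ\Theta^j .
\]
The map $\Theta$ preserves $\nu$, fixes $\eta_0$, and acts on the other energies as a Bernoulli shift. By the mean ergodic theorem for the measure $\eta_0^m\nu$,
\begin{equation}\label{eq:erg}
n^{-1}(F\circ C_n-F)\to h(\eta_0):=\nu[\psi\,|\,\eta_0]\qquad\text{in }L^2(\eta_0^m\nu).
\end{equation}

\emph{Step 2: The limit vanishes.} Let $b=(-e,0)$. Let $\tilde C_n$ carry the energy at $0$ to $ne$, and then the energy at $-e$ to $(n-1)e$. Permutations preserve $\nu$, so \eqref{eq:erg} gives
\[
n^{-1}(F\circ\tilde C_n-F)\to h(\eta_{-e})+h(\eta_0)\qquad\text{in probability}.
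\]
Apply $\nabla_b$ to both sides. We have $\nabla_b(F\circ\tilde C_n-F)=\xi_{b+ne}\circ\tilde C_n-\xi_b$, and the laws of the two terms do not depend on $n$. Hence $h(z)+h(z')$ is almost everywhere a function of $z+z'$. Differentiating in the sense of distributions shows that $h$ is affine. Finally, $\nu[h(\eta_0)]=\nu[\psi]=0$ and
\[
\nu[\eta_0^mh(\eta_0)]=\nu\big[(\eta_e^m-\eta_0^m)D_{b_i}F\big]=m\,c_m\,v_i(\xi)=0 .
\]
Since $\mathrm{Cov}(\eta_0^m,\eta_0)\ne0$, we get $h=0$. Applying $C_n^{-1}$ gives the same conclusion for carrying in the direction $-e$.

\emph{Step 3: Conclusion.} Join $x$ to $y$ by a shortest lattice path with at most $d$ straight pieces. Let $C$ carry the energy at $x$ along this path to the last site $y'$ before $y$. By Steps 1 and 2, $\nu[\eta_x^m(F\circ C-F)^2]=o(|x-y|^2)$. The function $F_1=(\Pi_{\{y',y\}}F)\circ C$ satisfies $D_{xy}F_1=0$, and $F\circ C-F_1=(D_{y'y}F)\circ C$. Hence
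\[
\nu[\eta_x^m(F-F_1)^2]=o(|x-y|^2).
\]
In the same way there is $F_2$ with $D_{xy}F_2=0$ and $\nu[\eta_y^m(F-F_2)^2]=o(|x-y|^2)$. As $\Pi_{\{x,y\}}(\eta_x\wedge\eta_y)^m$ is a constant multiple of $s_{xy}^m$,
\[
\nu[s_{xy}^m(F_1-F_2)^2]=C\,\nu[(\eta_x\wedge\eta_y)^m(F_1-F_2)^2]=o(|x-y|^2).
\]
Using $s_{xy}^m\le\eta_x^m+\eta_y^m$, we obtain $\nu[s_{xy}^m(F-F_1)^2]=o(|x-y|^2)$. This quantity bounds $\nu[s_{xy}^m(D_{xy}F)^2]$.
\end{proof}

\begin{proposition}[Small approximate primitives]\label{prop:prim}
There are bounded functions $G=G^{(\ell)}$ such that, as $\ell\to\infty$,
\[
\|G\|=o(\ell^{1+d/2}),\qquad\max_{b\subset\La_\ell}\|\nabla_bG-\xi_b\|_b\to0 .
\]
\end{proposition}

\begin{proof}
Let $F$ be a primitive on $\La=\La_\ell$. Put $n=|\La|$, $\delta=\ell^{-1-d/2}$ and $Y=e^{\mathrm i\delta F}$. By Proposition~\ref{prop:long}, $\nu[s_{xy}^m|D_{xy}Y|^2]=o(1/n)$ uniformly in $x,y\in\La$. For a third site $z\in\La$, inequality \eqref{eq:poinc} on $\triangle=\{x,z,y\}$ gives
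\[
\nu\big[\eta_z^m|D_{xy}Y|^2\big]\le\nu\big[E_\triangle^m|Y-\Pi_\triangle Y|^2\big]=o(1/n).
\]
Now average over $z$. The average of $\eta_z^m$ is at least $c_m/2$ outside an event of probability $e^{-cn}$, and $|Y|=1$. So $\|D_{xy}Y\|^2=o(1/n)$, and Lemma~\ref{lem:MF} yields $\|Y-\Pi_\La Y\|\to0$.

Set $G=\delta^{-1}\mathrm{Im}\big(Y\,\overline{\Pi_\La Y}\big)$. Then $|G|\le\delta^{-1}|Y-\Pi_\La Y|$, which gives the first claim. For $b\subset\La$ we have $\nabla_bG=\delta^{-1}\mathrm{Im}\big(Y\,\overline{\Pi_\La Y}\,(e^{\mathrm i\delta\xi_b}-1)\big)$, and therefore
\[
|\nabla_bG-\xi_b|\le|\xi_b|\,|Y-\Pi_\La Y|+\big|\delta^{-1}(e^{\mathrm i\delta\xi_b}-1)-\mathrm i\xi_b\big| .
\]
The functions $w_b\xi_b^2$ are translates of $d$ integrable functions, so they are uniformly integrable. The second claim follows.
\end{proof}

\subsection{Localisation}
Write $G_A=\nu[G\,|\,\eta_A]$. We choose a set $A$ whose boundary sites have little influence on $G_A$.

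\begin{lemma}\label{lem:select}
For $G\in L^2(\nu)$ and $\ell\ge1$, there are $j\in(\ell/2,\ell]$ and $A\subset\La_j$ such that, with $p(x)=j+1-|x|$,
\[
\sum_{x\in\La_j\setminus A}p(x)\le2\ell^{d-1},\qquad\|G_A-G_{A\setminus\{x\}}\|\le\ell^{-d/2}\|G\|\,p(x)\quad\text{for }x\in A .
\]
\end{lemma}

\begin{proof}
We may assume $G\ne0$. Put $\lambda=\ell^{-d}\|G\|^2$. For $0\le j\le\ell$, let $A_j$ attain
\[
M_j=\min_{A\subset\La_j}\Big\{\|G_A\|^2+\lambda\sum_{x\in\La_j\setminus A}(j+1-|x|)^2\Big\}\in[0,\|G\|^2].
\]
Comparing $A_j$ with $A_j\setminus\{x\}$ gives the second bound, for every $j$. Using $A_j\cap\La_{j-1}$ as a competitor for $M_{j-1}$ gives
\[
M_j-M_{j-1}\ge\lambda\sum_{x\in\La_j\setminus A_j}(j+1-|x|).
\]
Summing over $j\in(\ell/2,\ell]$ shows that the first bound holds for some $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Take $G$ from Proposition~\ref{prop:prim}, and $j$ and $A$ from Lemma~\ref{lem:select}. Let $A^\circ$ be the set of sites of $A$ all of whose neighbours lie in $A$. The function $g=G_{A^\circ}$ is bounded and local. By translation invariance,
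\begin{equation}\label{eq:avg}
\big\||\La_j|^{-1}\dd g-\xi\big\|_1\le|\La_j|^{-1}\sum_{b=(x,x+e_i)}\big\|\nabla_bg-\mathbf 1_{x\in\La_j}\xi_b\big\|_b .
\end{equation}
We show that the sum is $o(\ell^d)$.

\emph{Interior bonds.} If $b\subset A^\circ$, then $\nabla_bg=\nu[\nabla_bG\,|\,\eta_{A^\circ}]$, and this conditional expectation is an orthogonal projection for $\|\cdot\|_b$. Fix $R$. For all but $C_R\ell^{d-1}$ sites $x\in\La_j$ we have $x+\La_R\subset A^\circ$. For the bonds based at these sites,
\[
\|\nabla_bg-\xi_b\|_b\le o(1)+\big\|\xi_b-\nu[\xi_b\,|\,\eta_{x+\La_R}]\big\|_b ,
\]
and the last term tends to zero as $R\to\infty$. The other bonds contained in $A^\circ$, and the bonds disjoint from $A^\circ$, contribute at most $C_R\ell^{d-1}$ in total.

\emph{Boundary bonds.} Let $b$ join $x\in A^\circ$ to $y\notin A^\circ$, so that $y\in A$. Let $I_y$ denote integration over $\eta_y$, and put $h=G_{A^\circ\cup\{y\}}-G_{A^\circ\setminus\{x\}}$. Then $\nabla_bg=\nabla_bI_yh$, and \eqref{eq:equiv} gives
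\[
\|\nabla_bg\|_b^2\le C\,\nu\big[(1+\eta_x^m)(I_yh)^2\big].
\]
Split $h=D_bh+\bar h$, where $\bar h=\Pi_bh$. By Jensen's inequality,
\[
\nu[\eta_x^m(I_yD_bh)^2]\le\nu[s_b^m(D_bG)^2]\le C .
\]
For the other part, the Cauchy--Schwarz inequality gives $(I_y\bar h)^2\le2^\gamma I_y[\bar h^2e^{-\eta_y/2}]$. Also $\Pi_be^{-\eta_y/2}\le C\min\{1,s_b^{-\gamma}\}$. Since $m\le\gamma$,
\[
\nu[\eta_x^m(I_y\bar h)^2]\le2^\gamma\nu\big[\bar h^2s_b^m\,\Pi_be^{-\eta_y/2}\big]\le C\|h\|^2 .
\]
Thus $\|\nabla_bg\|_b\le C(1+\|h\|)$. Because $\nu$ is a product measure,
\[
\|h\|\le\|G_A-G_{A\setminus\{x\}}\|+\|G_A-G_{A\setminus\{y\}}\|\le\ell^{-d/2}\|G\|\big(p(x)+p(y)\big).
\]
The site $y$ has a neighbour $z\notin A$. If $z\in\La_j$, then $p(x),p(y)\le3p(z)$. Otherwise $p(x),p(y)\le2$. Hence the sum of $p(x)+p(y)$ over all boundary bonds is at most $C\ell^{d-1}$. These bonds contribute at most $C\ell^{d-1}(1+\ell^{-d/2}\|G\|)=o(\ell^d)$ to the sum in \eqref{eq:avg}. So $\xi\in\cX_1$.
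\end{proof}

\begin{corollary}\label{cor:harm}
Let $\xi$ be a closed form at temperature $\theta$ that is orthogonal to $\cX_\theta$, and let $v=v(\xi)$. Then
\[
\|\xi\|_\theta^2=\kappa\theta^m|v|^2,\qquad\theta^{-1}\langle\xi,\omega^i\rangle_\theta=\kappa\theta^mv_i .
\]
\end{corollary}

\begin{proof}
Let $Q$ be the orthogonal projection onto $\cX_\theta^\perp$. By Theorem~\ref{thm:closed} and Lemma~\ref{lem:slope}, $\xi=\theta^{-1}\sum_iv_iQ\omega^i$. By \eqref{K1}, the scalar product is invariant under coordinate reflections and permutations. Together with scaling, this gives $\langle Q\omega^i,Q\omega^j\rangle_\theta=\kappa\theta^{2+m}\delta_{ij}$.
\end{proof}

\section{Variational formulation of the systems}\label{sec:var}

\subsection{The heat equation}

\begin{lemma}\label{lem:macro}
Let $(\sy,v)$ have the integrability and property (b) of Theorem~\ref{thm:EDI}, and let $U$ be a smooth positive solution of \eqref{eq:HE}. Then
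\[
\kappa\int\theta^m\big(v\cdot\nabla U-U|v|^2\big)\,\dd\sy_t\le\gamma\int\partial_tU\,\frac{(\theta/U)^m-1}m\,\dd\sy_t .
\]
\end{lemma}

\begin{proof}
From $U|v-\nabla\log U|^2\ge0$ we get $v\cdot\nabla U-U|v|^2\le|\nabla U|^2/U-v\cdot\nabla U$. By (b) with $\varphi=\partial_iU$, the left-hand side of the claim is at most
\[
\kappa\int\theta^m\Big(\frac{|\nabla U|^2}U+\frac{\Delta U}m\Big)\dd\sy_t=\frac\kappa m\int\Big(\frac\theta U\Big)^m\Div(U^m\nabla U)\,\dd\sy_t .
\]
Now use \eqref{eq:HE} and $\int\partial_tU\,\dd u=0$.
\end{proof}

\subsection{The forward Kolmogorov equation}\label{sec:FKE}
From now on the initial laws are regular, and we often drop the indices $t$ and $N$. Functions of $E$ are stationary for \eqref{eq:FKE}, so the pointwise bounds of Definition~\ref{def:reg} persist in time. They give $|\log f_A|\le C_N'(1+E)$ and $|\partial_tf|\le C_N'(1+E)e^{-E/C_N}$. Hence each $S_t(A)$ is continuously differentiable, and
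\begin{equation}\label{eq:Sdot}
\dot S(A)=-N^2\sum_b\cE_b(f,\log f_A),\qquad\text{where }\cE_b(f,g)=\frac12\int\nabla_bf\,\nabla_bg\,\dd\M_b .
\end{equation}
Bonds disjoint from $A$ contribute nothing. For $b\subset A$, the term is the dissipation $\cD_b(f_A):=\cE_b(f_A,\log f_A)\ge0$. The function $(z,z')\mapsto(z-z')(\log z-\log z')$ is convex and one-homogeneous, so $\cD_b(f_A)$ increases with $A$. We shall also use
\begin{equation}\label{eq:elem}
(z-z')(\log z-\log z')\ge\frac{2(z-z')^2}{z+z'}\ge2(z'-z)\psi-\frac{z+z'}2\psi^2,\qquad\psi\in\R .
\end{equation}
The entropy inequality gives $\mu_0[E]\le CN^d$. Since $H(\mu_t|\nu_1)=S_t(\T_N)+\mu_t[E]$, we obtain the a priori bounds
\begin{equation}\label{eq:apriori}
\sup_{t\le T}\big(H(\mu_t|\nu_1)+\mu_t[E]\big)\le CN^d,\qquad\int_0^T\sum_b\cD_b(f_t)\,\dd t\le CN^{d-2}.
\end{equation}

\begin{definition}[Weighted relative entropy]
Let $U>0$ be smooth, and write $U_x=U_t(x/N)$. Let $H_t(A)$ be the relative entropy of the marginal of $\mu_t$ on $A$ with respect to that of $\nu^N_{U_t}$. We set
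\[
\cK_N(t)=N^{-d}\int_0^\infty H_t\big(\{x:U_x>r\}\big)\,\dd r .
\]
\end{definition}

Since $H_t(A)$ increases with $A$,
\begin{equation}\label{eq:compare}
\min U\cdot H(\mu_t|\nu^N_{U_t})\le N^d\cK_N(t)\le\max U\cdot H(\mu_t|\nu^N_{U_t}).
\end{equation}

\begin{proposition}[Chain rule]\label{prop:chain}
The function $\cK_N$ is Lipschitz on $[0,T]$, and for almost every $t$,
\[
\frac{\dd}{\dd t}\cK_N\le\|\partial_t\log U\|_\infty\,\cK_N+\cP_N^U-N^{-d}\sum_x\partial_tU_x\Big(\frac{\mu_t[\eta_x]}{U_x}-\gamma\Big).
\]
\end{proposition}

\begin{proof}
Fix a total order $\prec$ on $\T_N$. Let $K_x^\prec\ge0$ and $h_x^\prec$ be the increments of $H_t$ and $S_t$ when $x$ is added to $\{y:y\prec x\}$. Then
\begin{equation}\label{eq:Kh}
K_x^\prec=h_x^\prec+\mu_t[\eta_x]/U_x+\gamma\log U_x .
\end{equation}
The reference measure is a product, so conditioning on more sites increases a conditional relative entropy. Hence $H_t(A)\le\sum_{x\in A}K_x^\prec$ for every $A$, with equality if $A$ is an initial segment. Integrating over the level sets of $U$ gives
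\[
N^d\cK_N=\min_\prec\sum_xU_xK_x^\prec=\min_\prec\sum_xU_xh_x^\prec+\mu_t[E]+\gamma\sum_xU_x\log U_x ,
\]
and the minimum is attained by any order along which $U_x$ is non-increasing. So $\cK_N$ is a minimum of finitely many $C^1$ functions. At a time where it is differentiable, its derivative is that of any minimising function.

Take such an order. The term $\mu_t[E]$ is constant, and $\sum_xU_x\dot h_x^\prec=N^d\cP_N^U$. By \eqref{eq:Kh}, the remaining terms of the derivative are
\[
\sum_x\partial_tU_x\big(h_x^\prec+\gamma\log U_x+\gamma\big)=\sum_x\partial_tU_x\,K_x^\prec-\sum_x\partial_tU_x\big(\mu_t[\eta_x]/U_x-\gamma\big).
\]
The first sum on the right is at most $\|\partial_t\log U\|_\infty N^d\cK_N$.
\end{proof}

\section{Convergence}
Fix $T$, and extract subsequences without relabelling. For a box $\La\subset\Z^d$, let $f^N_\La(t,u,\cdot)$ be the $\pi$-density of $(\eta_{\lfloor Nu\rfloor+z})_{z\in\La}$ under $\mu_t^N$. Integrals involving $f^N_\La$ include $\dd t\,\dd u$ over $[0,T]\times\T^d$, unless another time interval is indicated. A prime denotes evaluation at $\eta^{b,a}$. We use Shearer's inequality: for any product measure $\nu$,
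\begin{equation}\label{eq:shearer}
\sum_xH(\mu_{x+\La}|\nu_{x+\La})\le|\La|\,H(\mu|\nu),
\end{equation}
where the subscripts denote marginals.

\subsection{Compactness of curves}\label{sec:curves}

\begin{proposition}\label{prop:curves}
Along a subsequence, for all boxes $\La$ and bonds $b\subset\La$, the following holds.
\begin{enumerate}[label=(\roman*)]
\item $f^N_\La$ converges to some $f_\La$, weakly in $L^1(\pi)$ and in $L^1(\M_b)$.
\item $N\nabla_bf^N_\La$ converges weakly in $L^1(\M_b)$.
\item The $f_\La$ are the marginal densities of $\mathbb Q(\dd t,\dd u,\dd\eta)=\int\sy(\dd t,\dd u,\dd\theta)\,\nu_\theta(\dd\eta)$, where $\sy$ has Lebesgue marginal in $(t,u)$ and $\int\theta\,\dd\sy<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:apriori} and \eqref{eq:shearer}, the entropy of $f^N_\La\pi$ relative to $\dd t\,\dd u\,\nu_1$ is bounded. So $(f^N_\La)$ is relatively weakly compact in $L^1(\pi)$. By \eqref{K2} and $mq\le1$,
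\begin{equation}\label{eq:wq}
(\mu\otimes\beta)[w_b^q]\le C(1+\mu[s_b]).
\end{equation}
For any measurable set $Z$, H\"older's inequality now gives
\[
\int_Zf^N_\La\,\dd\M_b\le C\Big(\int_Zf_\La^N\,\dd\pi\,\dd\beta\Big)^{1-1/q}.
\]
Moreover, \eqref{eq:elem} and \eqref{eq:apriori} give
\begin{equation}\label{eq:CS}
\int_Z|N\nabla_bf^N_\La|\,\dd\M_b\le C\Big(\int_Z\big(f_\La^N+(f^N_\La)'\big)\dd\M_b\Big)^{1/2}.
\end{equation}
Thus both integrals tend to zero, uniformly in $N$, along any sequence of sets decreasing to the empty set. The Dunford--Pettis theorem and a diagonal argument yield (i) and (ii).

The limits $f_\La$ are consistent, and $\nabla_bf_\La=0$ by (ii). By Lemma~\ref{lem:finite}, $f_\La$ depends on $\eta$ only through $E_\La$. So, for almost every $(t,u)$, the limit law is exchangeable, has finite mean energy, and is a scaled Dirichlet law on $\La$ given $E_\La$. The averages
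\[
\hat\theta_\ell=E_{\La_\ell}/(\gamma|\La_\ell|)
\]
converge almost surely to a limit $\theta$. Dirichlet vectors are normalised vectors of independent Gamma variables, so the law of large numbers shows that the conditional law given $\theta$ is $\nu_\theta$. We have $\theta>0$ because $\eta_0>0$ almost surely. Fatou's lemma gives $\int\theta\,\dd\sy<\infty$.
\end{proof}

This proves Theorem~\ref{thm:EDI}(a). By the energy bound, (a) extends to local functions that grow at most like $E_\La^m$.

\subsection{Compactness of fluxes}
Under $\mathbb Q$, the temperature $\theta$ is a function of $\eta$. A function of $(t,u,\eta,a)$ therefore defines a form at temperature $\theta$ for $\sy$-almost every $(t,u,\theta)$, provided it is square integrable.

\begin{proposition}\label{prop:flux}
There is $\xi(t,u,\eta,a)$, with $\int\|\xi\|_\theta^2\,\dd\sy<\infty$, which is a closed form for $\sy$-almost every $(t,u,\theta)$. For bounded measurable $\psi(t,u,\eta_\La,a)$ and $b\subset\La$,
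\begin{equation}\label{eq:xi}
\int N\nabla_bf^N_\La\,\psi\,\dd\M_b\to\int(\nu_\theta\otimes\beta)[w_b\,\xi_b\,\psi]\,\dd\sy .
\end{equation}
For bounded measurable $\phi(t,u)\ge0$,
\begin{equation}\label{eq:lsc}
\liminf_{\ell\to\infty}\liminf_{N\to\infty}\int\phi\,N^2\sum_i\cD_{b_i}(f^N_{\La_\ell})\,\dd t\,\dd u\ge\int\phi\,\|\xi\|_\theta^2\,\dd\sy .
\end{equation}
\end{proposition}

\begin{proof}
We have $s_b^mD_bg=-s_b^m\int\nabla_bg\,\dd\beta$ and $\inf k>0$. Hence \eqref{eq:green} expresses $E_\La^mN(f^N_\La-\Pi_\La f^N_\La)$ as the image of $(N\nabla_bf^N_\La)_{b\subset\La}$ under a bounded operator between $L^1$ spaces. It therefore converges weakly in $L^1(\pi)$. Since $f_\La>0$, we can write the limit as $E_\La^mf_\La F_\La$. The operator $\nabla_b$ is bounded from $L^1(E_\La^m\pi)$ to $L^1(\M_b)$, and $\nabla_bf_\La=0$. So the limit of $N\nabla_bf^N_\La$ is $f_\La\xi_b^\La$, where $\xi_b^\La=\nabla_bF_\La$.

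By \eqref{eq:elem}, for bounded $\psi$,
\[
N^2\cD_b(f^N_\La)\ge\int N\nabla_bf^N_\La\,\psi\,\dd\M_b-\frac14\int\big(f^N_\La+(f^N_\La)'\big)\psi^2\,\dd\M_b
\]
at each $(t,u)$. Multiply by $\phi$, integrate, let $N\to\infty$, and optimise over $\psi$. This gives
\begin{equation}\label{eq:lsc0}
\liminf_{N\to\infty}\int\phi\,N^2\cD_b(f^N_\La)\,\dd t\,\dd u\ge\frac12(\mathbb Q\otimes\beta)\big[\phi\,w_b(\xi^\La_b)^2\big].
\end{equation}
Weak limits commute with taking marginals, so $(\xi_b^\La)_\La$ is a martingale for the measure $w_b\,\mathbb Q\otimes\beta$. It is bounded in $L^2$ by \eqref{eq:lsc0} and \eqref{eq:apriori}. Its limit $\xi_b$ satisfies \eqref{eq:xi} and \eqref{eq:lsc}. Translating $\La$ by $z$ amounts to translating $u$ by $z/N$, so the family $(\xi_b)$ is translation covariant.

Finally, fix $\La$. By \eqref{eq:poinc} and \eqref{eq:equiv}, the functions $F_{\La'}-\Pi_\La F_{\La'}$ form a Cauchy sequence in $L^2(E_\La^m\mathbb Q)$ as $\La'\uparrow\Z^d$. Their limit is a primitive of $\xi$ on $\La$.
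\end{proof}

\subsection{Identification of the limit}\label{sec:ident}
Let $v(t,u,\theta)$ be the slope of $\xi$ at $(t,u,\theta)$. By Lemma~\ref{lem:slope}, $\int\theta^m|v|^2\,\dd\sy<\infty$.

\begin{proposition}\label{prop:ident}
Theorem~\ref{thm:EDI}(b) holds. Moreover, $\xi$ is orthogonal to $\cX_\theta$ for $\sy$-almost every $(t,u,\theta)$.
\end{proposition}

\begin{proof}
Let $b=b_i$. The function $\eta_{e_i}^m-\eta_0^m$ has $\Pi_b$-average zero, so
\[
N\int\varphi\,(\eta_{e_i}^m-\eta_0^m)f^N_\La\,\dd\pi=-\int\varphi\,\frac{\eta_{e_i}^m-\eta_0^m}{w_b}\,N\nabla_bf^N_\La\,\dd\M_b ,
\]
where time runs over $[0,t]$. The quotient is bounded. By \eqref{eq:xi} and \eqref{eq:slope}, the right-hand side tends to $mc_m\int\varphi\,\theta^mv_i\,\dd\sy_t$. After a summation by parts, the left-hand side tends to $-c_m\int\partial_i\varphi\,\theta^m\,\dd\sy_t$. This is (b).

Now let $g$ be bounded and local, and let $\varphi$ be smooth and vanish near $t=0$ and $t=T$. Test \eqref{eq:FKE} with
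\[
\Phi=N^{-1-d}\sum_x\varphi_t(x/N)\,g\circ\tau_x .
\]
The term containing $\partial_t\Phi$ is $O(1/N)$. For a bond $b$ based at $x$, we have $N^{1+d}\nabla_b\Phi=\varphi_t(x/N)(\dd g)_b+O(1/N)$. So \eqref{eq:xi} and \eqref{eq:CS} give
\begin{equation}\label{eq:coclosed}
\int\varphi\,\langle\xi,\dd g\rangle_\theta\,\dd\sy=0 .
\end{equation}

To localise in $\theta$, replace $g$ by $g_\ell=g\,\chi(\log\hat\theta_\ell)$, where $\chi$ is bounded and Lipschitz. The part of $(\dd g_\ell)_i$ in which $\nabla_{b_i}$ acts on $g$ converges boundedly to $\chi(\log\theta)(\dd g)_i$. The other part has $O(\ell^{d-1})$ non-zero terms, one for each translate $\La$ of $\La_\ell$ that contains exactly one endpoint of $b_i$. Each term is bounded by $Cs_{b_i}/E_{\La\setminus b_i}$. By scaling, the norm of this part at temperature $\theta$ is at most $C\theta^{m/2}/\ell$. Hence \eqref{eq:coclosed} remains true with the additional factor $\chi(\log\theta)$.

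It follows that $\langle\xi,\dd g\rangle_\theta=0$ for $\sy$-almost every $(t,u,\theta)$. To conclude, let $g$ range over a countable family which, for every $\La$, is uniformly dense in the continuous compactly supported functions of $\eta_\La$. The corresponding forms are dense in every $\cX_\theta$.
\end{proof}

By Corollary~\ref{cor:harm}, we now have, $\sy$-almost everywhere,
\begin{equation}\label{eq:fourier}
\|\xi\|_\theta^2=\kappa\theta^m|v|^2,\qquad\theta^{-1}\langle\xi,\omega^i\rangle_\theta=\kappa\theta^mv_i .
\end{equation}

\subsection{Lower semicontinuity of the dissipation}\label{sec:lsc}
Fix a smooth $\phi>0$ and $t\le T$, and write $\phi_x$ for its value at $x/N$. By \eqref{eq:P} and \eqref{eq:Sdot},
\begin{equation}\label{eq:split}
\int_0^t\cP_N^\phi\,\dd t'=\mathrm{Flux}_N-\mathrm{Diss}_N .
\end{equation}
Here $\mathrm{Diss}_N$ collects the bonds contained in $A_r$, and $\mathrm{Flux}_N$ those with exactly one endpoint in $A_r$.

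\begin{proposition}\label{prop:diss}
We have $\liminf_N\mathrm{Diss}_N\ge\kappa\int\phi\,\theta^m|v|^2\,\dd\sy_t$.
\end{proposition}

\begin{proof}
Let $b$ be based at $x$. If $r<\min_{x+\La_\ell}\phi=\phi_x+O(\ell/N)$, then $x+\La_\ell\subset A_r$, and so $\cD_b(f_{A_r})\ge\cD_b(f_{x+\La_\ell})$. Discard all other values of $r$, and apply \eqref{eq:lsc} and \eqref{eq:fourier}.
\end{proof}

\subsection{The entropy flux}\label{sec:flux}

\begin{proposition}\label{prop:entflux}
We have $\limsup_N\mathrm{Flux}_N\le\kappa\int\theta^m\,v\cdot\nabla\phi\,\dd\sy_t$.
\end{proposition}

\begin{proof}
Consider triples $(t',b,r)$ with $t'\le t$ and $\min_b\phi\le r<\max_b\phi$. Let $\mathfrak m_N$ be the measure $N^{1-d}\,\dd t'\,\dd r$ on these triples, summed over $b$. Its marginal in $(t',b)$ is at most $CN^{-d}\,\dd t'$. For a given triple, put $A=A_r$, and let $x\in A$ and $y\notin A$ be the endpoints of $b$. Then
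\[
\mathrm{Flux}_N=-\int\frac N2\Big(\int\nabla_bf\;\zeta\,\dd\M_b\Big)\dd\mathfrak m_N,\qquad\zeta=\nabla_b\log f_A .
\]
Let $\La$ be the translate of $\La_\ell$ centred at the base point of $b$, and put
\[
n=|\La|,\qquad\hat\theta=E_\La/(\gamma n),\qquad\zeta^0=-(\eta_x'-\eta_x)/\hat\theta .
\]
The function $\zeta^0$ is local and bounded by $\gamma n$. Both $\zeta$ and $\zeta^0$ change sign under the involution. Let $\mathrm{Flux}^0_N$ be defined like $\mathrm{Flux}_N$, with $\zeta^0$ in place of $\zeta$.

\emph{Step 1: The main term.} The function $\zeta^0$ does not depend on $r$. Integrating over $r$, for either sign of $\phi_{z+e_i}-\phi_z$, gives
\[
\mathrm{Flux}^0_N=N^{2-d}\int_0^t\sum_{b=(z,z+e_i)}(\phi_{z+e_i}-\phi_z)\,\cE_b\big(f,\eta_{z+e_i}/\hat\theta\big)\,\dd t'.
\]
By \eqref{eq:xi}, this converges to $\sum_i\int\partial_i\phi\,\langle\xi,\omega^i/\hat\theta_\ell\rangle_\theta\,\dd\sy_t$. By scaling, $\|\omega^i/\hat\theta_\ell-\omega^i/\theta\|_\theta=o(1)\,\theta^{m/2}$ as $\ell\to\infty$, uniformly in $\theta$. In view of \eqref{eq:fourier},
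\[
\lim_{\ell\to\infty}\lim_{N\to\infty}\mathrm{Flux}^0_N=\kappa\int\theta^mv\cdot\nabla\phi\,\dd\sy_t .
\]

\emph{Step 2: A one-sided bound for the error.} Put $Z=\zeta-\zeta^0$. By antisymmetry, the Cauchy--Schwarz inequality and \eqref{eq:elem},
\[
-\frac12\int\nabla_bf\,Z\,\dd\M_b=\int_{f>f'}(f-f')\,Z\,\dd\M_b\le\cD_b(f)^{1/2}\Big(\int fZ_+^2\,\dd\M_b\Big)^{1/2}.
\]
Let $\mathbf E$ denote integration against the finite measure $\mathfrak m_N\otimes\mu_{t'}\otimes\beta$. By \eqref{eq:apriori},
\[
\mathrm{Flux}_N-\mathrm{Flux}_N^0\le C\,\mathbf E[w_bZ_+^2]^{1/2}.
\]
For $\epsilon>0$, \eqref{eq:wq} and H\"older's inequality give
\[
\mathbf E[w_bZ_+^2]\le C\epsilon^2+C\,\mathbf E[w_bZ_+^4]^{1/2}\,\mathbf E[\mathbf 1_{Z>\epsilon}]^{(1-1/q)/2}.
\]
It therefore suffices to prove two claims:
\begin{gather}
\sup_\ell\limsup_{N\to\infty}\mathbf E[w_bZ_+^4]<\infty,\label{eq:claim1}\\
\lim_{\ell\to\infty}\limsup_{N\to\infty}\mathbf E[\mathbf 1_{|Z|>\epsilon}]=0\quad\text{for all }\epsilon>0.\label{eq:claim2}
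\end{gather}

\emph{Step 3: Proof of \eqref{eq:claim1}.} Under $\nu_\theta$, the moments of $s_b/\hat\theta$ are bounded uniformly in $\ell$ and $\theta$. By Proposition~\ref{prop:curves}, $\limsup_N\mathbf E[w_b|\zeta^0|^4]\le C\int\theta^m\,\dd\sy$.

For $\zeta$, let $p=f_A/f_{A\setminus\{x\}}$ be the conditional $\pi$-density of $\eta_x$ given $\eta_{A\setminus\{x\}}$. The jump does not change $\eta_{A\setminus\{x\}}$, so $\zeta=\log p(\eta_x')-\log p(\eta_x)$. Put
\[
Z_1=\frac{(1+\eta_x)^{-\gamma-1}}{p(\eta_x)},\qquad Z_2=s_b^\gamma\,p(\eta_x').
\]
Then $\mu[Z_1]=\int(1+z)^{-\gamma-1}\pi(\dd z)<\infty$. Since $\gamma\ge1$, we have $\beta(\dd a)\le Ca^{\gamma-1}\dd a$, and so $\int Z_2\,\dd\beta\le C\int p\,\dd\pi=C$. Thus $\log_+Z_1$ and $\log_+Z_2$ have bounded moments of every order under $\mu\otimes\beta$. Moreover,
\[
\zeta_+\le\log_+Z_1+\log_+Z_2+(\gamma+1)\log(1+s_b)+\gamma\log_+(1/s_b).
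\]
For the first two terms use \eqref{eq:wq} and H\"older's inequality. For the last two use $s^m\big(\log^4(1+s)+\log_+^4(1/s)\big)\le C(1+s)$, which holds because $0<m<1$. We obtain $(\mu\otimes\beta)[w_b\zeta_+^4]\le C(1+\mu[s_b])$, and \eqref{eq:claim1} follows from \eqref{eq:apriori}.

\emph{Step 4: Proof of \eqref{eq:claim2}.} Let $\tilde f=\Pi_\La f$. By \eqref{eq:green}, \eqref{eq:elem} and \eqref{eq:apriori}, the $\mathfrak m_N$-integral of $\int E_\La^m|f-\tilde f|\,\dd\pi$ is $O(1/N)$ for fixed $\ell$. By Proposition~\ref{prop:curves}, $\mathbf E[\mathbf 1_{E_\La<\delta}]\to0$ as $\delta\to0$, uniformly in $N$. Hence
\begin{equation}\label{eq:TV}
\lim_{N\to\infty}\int\|f-\tilde f\|_{L^1(\pi)}\,\dd\mathfrak m_N=0 .
\end{equation}

Call a triple \emph{good} if $\La\cap A$ and $\La\setminus A$ each contain at least $n/4$ sites. Suppose that $|\nabla\phi|\ge\delta$ at the base point of $b$. For large $N$, Taylor's formula shows that $A$ agrees in $\La$ with a half-space through that point, except on a slab of width four. So the triple is good if $\ell$ exceeds a constant depending only on $d$. The triples with $|\nabla\phi|<\delta$ have measure at most $C\delta+O(1/N)$. Thus the measure of the triples that are not good tends to zero as $N\to\infty$.

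For a good triple, put
\[
\La'=\La\cap A\setminus\{x\},\qquad n_2=|\La\setminus A|,\qquad\check\theta=E_{\La'}/(\gamma|\La'|).
\]
The quantity $\check\theta$ is a function of $\eta_{A\setminus\{x\}}$. Consider the Dirichlet law on $\La$ with a given total energy. Conditionally on $\eta_{\La'}$, the energy $\eta_x$ is $E_\La-E_{\La'}$ times a $\mathrm{Beta}(\gamma,\gamma n_2)$ variable. As $\ell\to\infty$, the ratios of $(E_\La-E_{\La'})/(\gamma n_2)$ and of $\check\theta$ to $\hat\theta$ tend to one in probability. Also, $\gamma n_2$ times the Beta variable converges in total variation to the law $\rho_1\pi$, by Scheff\'e's lemma. So the mean $L^1$ distance between the conditional density of $\eta_x$ and $\rho_{\check\theta}$ is at most some $\epsilon_\ell\to0$. By scaling, $\epsilon_\ell$ does not depend on the total energy, and it is uniform over good triples.

The law $\tilde f\pi$ is a mixture of these laws, and the map $f\mapsto f_A-f_{A\setminus\{x\}}\,\rho_{\check\theta}(\eta_x)$ is linear. Therefore
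\[
\mu\Big[\Big|1-\frac{\rho_{\check\theta}(\eta_x)}{p(\eta_x)}\Big|\Big]=\big\|f_A-f_{A\setminus\{x\}}\,\rho_{\check\theta}\big\|_{L^1(\pi)}\le2\|f-\tilde f\|_{L^1(\pi)}+\epsilon_\ell .
\]
With \eqref{eq:TV}, this shows that $p(\eta_x)/\rho_{\check\theta}(\eta_x)\to1$ in measure, as $N\to\infty$ and then $\ell\to\infty$.

Under $\mu\otimes\beta$, the configuration $\eta'$ has density $\Pi_bf$, and $\|\Pi_bf-f\|_{L^1}\le2\|f-\tilde f\|_{L^1}$. So $p(\eta_x')/\rho_{\check\theta}(\eta_x')\to1$ in measure as well. Consequently
\[
\zeta+(\eta'_x-\eta_x)/\check\theta\to0\qquad\text{in measure}.
\]
Finally, $s_b|1/\check\theta-1/\hat\theta|\to0$ in probability under the Dirichlet laws, and hence in measure by \eqref{eq:TV}. This proves \eqref{eq:claim2}.
\end{proof}

\subsection{Proof of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:EDI}]
Part (a) follows from Proposition~\ref{prop:curves} and part (b) from Proposition~\ref{prop:ident}. Part (c) follows from \eqref{eq:split} and Propositions~\ref{prop:diss} and~\ref{prop:entflux}.
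\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $H(\mu_0^N|\nu^N_{U_0})=O(N^d)$. Then $\mu_0^N[E]$ and $H(\mu_0^N|\nu_1)$ are also $O(N^d)$.

\emph{Step 1: Reduction to regular laws.} Fix $N$ and $t$. Truncate the density of $\mu_0^N$ relative to $\nu^N_{U_0}$ to the interval $[1/j,j]$, and normalise. As $j\to\infty$, the truncated laws converge in total variation, and their relative entropies converge. Their evolutions at time $t$ converge in total variation, and relative entropy is lower semicontinuous. For a large $j=j(N)$, the initial relative entropy thus increases by at most one, and that at time $t$ decreases by at most one. The truncated laws are regular, so it suffices to treat regular laws.

\emph{Step 2: Gronwall's inequality.} By \eqref{eq:apriori} and \eqref{eq:compare}, the functions $\cK_N$ are uniformly bounded on $[0,T]$. Put $\cK=\limsup_N\cK_N$. Fix $t$, take a subsequence along which $\cK_N(t)\to\cK(t)$, and apply Theorem~\ref{thm:EDI} to it. Let
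\[
R_x=\frac1{\gamma|\La_\ell|}\sum_{y\in x+\La_\ell}\frac{\eta_y}{U_y}.
\]
By the energy bound and the smoothness of $U$,
\[
N^{-d}\sum_x\partial_tU_x\Big(\frac{\mu[\eta_x]}{U_x}-\gamma\Big)=\gamma N^{-d}\sum_x\partial_tU_x\,\mu[R_x-1]+O(\ell/N).
\]
By Theorem~\ref{thm:EDI}(c) and Lemma~\ref{lem:macro}, and then by part (a) extended to growth of order $m$,
\begin{align*}
\limsup_{N\to\infty}\int_0^t\cP_N^U\,\dd t'&\le\gamma\int\partial_tU\,\frac{(\theta/U)^m-1}m\,\dd\sy_t\\
&=\lim_{\ell\to\infty}\lim_{N\to\infty}\gamma\int_0^tN^{-d}\sum_x\partial_tU_x\,\mu_{t'}\Big[\frac{R_x^m-1}m\Big]\dd t'.
\end{align*}
For $R>0$ we have
\[
0\le R-1-\frac{R^m-1}m\le I(R):=R-1-\log R .
\]
Integrating Proposition~\ref{prop:chain} in time and using Fatou's lemma, we obtain
\begin{equation}\label{eq:gron}
\cK(t)\le\cK(0)+C\int_0^t\cK\,\dd t'+C\limsup_{\ell\to\infty}\limsup_{N\to\infty}\int_0^tN^{-d}\sum_x\mu_{t'}[I(R_x)]\,\dd t'.
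\end{equation}

Let $n=|\La_\ell|$. Under $\nu^N_{U_{t'}}$, the variable $\gamma nR_x$ has the Gamma law with shape $\gamma n$ and scale one. By Chernoff's bound, $\gamma nI(R_x)$ exceeds $r$ with probability at most $2e^{-r}$. So $\exp(\gamma nI(R_x)/2)$ has mean at most $3$. The entropy inequality on $x+\La_\ell$ and \eqref{eq:shearer} give
\[
N^{-d}\sum_x\mu_{t'}[I(R_x)]\le\frac2\gamma N^{-d}H\big(\mu_{t'}|\nu^N_{U_{t'}}\big)+\frac{2\log3}{\gamma n}.
\]
By \eqref{eq:compare}, the last term of \eqref{eq:gron} is thus at most $C\int_0^t\cK\,\dd t'$. The constants in these last estimates depend only on $U$, $T$ and $\gamma$. Gronwall's lemma gives $\cK(t)\le e^{Ct}\cK(0)$, and \eqref{eq:compare} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $X=N^{-d}\sum_x\varphi(x/N)(\eta_x-\gamma U_x)$. For small $\lambda>0$, independence gives $\nu^N_{U_t}[e^{\lambda N^d|X|}]\le2e^{C\lambda^2N^d}$. By the entropy inequality and Theorem~\ref{thm:main}, $\limsup_N\mu_t^N[|X|]\le C\lambda$. Letting $\lambda\to0$ proves the first claim. Next,
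\[
H(\mu_t^N|\nu_1)=H(\mu_t^N|\nu^N_{U_t})+\sum_x\big((1-1/U_x)\,\mu_t^N[\eta_x]-\gamma\log U_x\big).
\]
Hence $N^{-d}H(\mu^N_t|\nu_1)\to\gamma\int(U_t-1-\log U_t)\,\dd u$. The second claim follows from \eqref{eq:macro} with $\phi=1$.
\end{proof}

\appendix
\section{The Gaspard--Gilbert kernels}\label{app}
We check Assumption~\ref{ass} for the two kernels of \cite{GG08,GG09}; see also \cite{GKS,Sas15}. We write them as densities with respect to $\beta$ and omit constant factors. In both cases $m=1/2$, and the symmetries in \eqref{K1} can be read off from the formulas. The dimension of the balls is unrelated to the dimension $d$ of the lattice.

\subsubsection*{Hard spheres}
Here $\gamma=3/2$ and
\[
k(a,a')=\bigg(\frac{\min\{a,1-a,a',1-a'\}}{a(1-a)\,a'(1-a')}\bigg)^{1/2}.
\]
Put $\bar a=\min\{a,1-a\}$. Then $k$ is comparable to $\max\{\bar a,\bar a'\}^{-1/2}$. So $\inf k>0$, and $k(a,a')^2\le C/\bar a'$ is $\beta$-integrable in $a'$. Thus \eqref{K2} holds with $q=2$.

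\subsubsection*{Hard discs}
Here $\gamma=1$. Let $\lambda_-\le\lambda_+$ be the numbers $\min\{a,a'\}$ and $1-\max\{a,a'\}$ in increasing order. Then
\[
k(a,a')=\int_0^{\lambda_-}\frac{\dd z}{\sqrt{z(\lambda_--z)(\lambda_+-z)}}=\frac2{\sqrt{\lambda_+}}\,\mathrm K\Big(\sqrt{\lambda_-/\lambda_+}\Big),
\]
where $\mathrm K$ is the complete elliptic integral of the first kind. Since $\mathrm K\ge\pi/2$, the kernel is bounded below. We have $\mathrm K(\sqrt r)\le C(1+|\log(1-r)|)$, $\lambda_+-\lambda_-=|1-a-a'|$ and $\lambda_+\ge\bar a'$. Therefore
\[
k(a,a')\le C\,(\bar a')^{-1/2}\big(1+\big|\log|1-a-a'|\big|\big),
\]
and H\"older's inequality gives \eqref{K2} with $q=3/2$.

\end{document}
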